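\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[left=3cm,right=3cm,top=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lk}{\mathfrak{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lp}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
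\newtheorem{corollary}[definition]{Corollary}

\title{Hodge theory and spectral gap on loop space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The loop space of a compact Lie group carries the Wiener measure and a Dirac type operator $d+d^*$ acting on square-integrable differential forms. For simply connected groups, we prove that its square is Fredholm in every degree, and that the harmonic forms compute the real cohomology of the loop space. In degree zero this is the Poincar\'e inequality on loop groups, a problem that goes back to the work of Gross. We deduce the Poincar\'e inequality on the loop spaces of all compact, simply connected symmetric spaces, including the spheres. Our main technique is a Hardy inequality that expresses the instability of long geodesics. It makes the $L^2$-cohomology insensitive to exponential weights, and so allows us to compute it from the path fibration.
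\end{abstract}

\tableofcontents

\section{Introduction}

In this article we prove a Hodge theorem for the Wiener measure on loop groups. Let $G$ be a compact, simply connected Lie group, and let $\Omega G$ be the space of continuous based loops, equipped with the pinned Wiener measure $\mu$. The based loops of finite energy act on $\Omega G$ and leave $\mu$ quasi-invariant. Their Lie algebra $\h$ is a Hilbert space and serves as the tangent space. This gives Hilbert spaces $L^2(\Omega G,\Lambda^p\h)$ of differential forms, an exterior derivative $d$, and a Dirac type operator
\begin{equation*}
D=d+d^*\text{.}
\end{equation*}
We write $\Box_p$ for the restriction of $D^2$ to $p$-forms. Our main result (Theorem \ref{th:main}) is that for every $p\geq 0$ the operator $\Box_p$ is Fredholm, and
\begin{equation*}
\ker \Box_p\cong H^p(\Omega G,\R)\text{.}
\end{equation*}
Thus $D$ has an index, graded by the form degree. In terms of the exponents $m_1,\dots,m_r$ of $G$, it is
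\begin{equation*}
\sum_{p\geq 0}(-t)^p\dim\ker\Box_p=\prod_{i=1}^r\frac{1}{1-t^{2m_i}}\text{.}
\end{equation*}
We prove the theorem more generally for the space of paths from the identity to a closed subgroup $K$, which is a model for the loop space of $G/K$. The case $p=0$ is the Poincar\'e inequality
\begin{equation*}
\Var_\mu(F)\leq C\int_{\Omega G}|dF|^2\,d\mu
\end{equation*}
(Corollary \ref{co:gap}). We deduce the same inequality on the based loop space of every compact, simply connected symmetric space (Theorem \ref{th:symmetric}).

The proof has three steps.
\begin{enumerate}[(1)]
\item The obstacle to Hodge theory on $\Omega G$ is a random vector $b\in\g$, the mean velocity of a loop. It enters the Weitzenb\"ock formula through a term of size $|b|$ and of indefinite sign. We show that $|b|$ is bounded by an \emph{arbitrarily small} multiple of the Dirichlet form, up to an additive constant (Theorem \ref{th:hardy}). Heuristically, the $n$-th Fourier mode along a geodesic of speed $v$ is unstable at a rate of order $v/n$, and the harmonic series diverges.
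\item This makes $\Box_p$ invertible on the region where $b$ is large. We conclude that the $L^2$-cohomology is unchanged by small exponential weights (Proposition \ref{prop:weights}).
\item The path fibration is not locally trivial in the $L^2$-sense, since the measures on nearby fibres differ by the unbounded factor $e^{-\la\xi,b\ra}$. By (2), it is locally trivial in cohomology (Proposition \ref{prop:local}). Its total space is Gaussian and has no cohomology in positive degrees, and this determines the cohomology of the fibre.
\end{enumerate}

Our motivation is the search for an index theory on loop space, initiated by Witten \cite{Wi82,Wi88}. Following Stolz and Teichner \cite{ST05}, Kristel and Waldorf \cite{KW20} equipped the spinor bundle on loop space with a Connes fusion product; see also \cite{KLW22,Lu23}. They name the construction of a Dirac type operator on loop space as one of the two big problems behind their work. Taubes \cite{Ta89} constructed such an operator on the normal bundle of the constant loops, and the index on the whole loop space is usually treated formally, as in \cite{DH26}. We consider the other operator of Witten's picture, the de Rham--Dirac operator, for which Jones and L\'eandre \cite{JL91} proposed to use the Wiener measure. Our theorem shows that this operator has an index on the entire curved loop space, and that its kernel sees the global topology.

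The closest earlier results are the following. Gross proved a logarithmic Sobolev inequality on $\Omega G$ with the additional potential $|b|^2$ \cite{Gr91}, and showed that $\ker\Box_0$ consists of the constants \cite{Gr93}. Aida proved that $\ker\Box_1=0$ \cite{Ai11}. Neither result gives a spectral gap. Weak and local Poincar\'e inequalities on loop spaces are established in \cite{Ai98,Eb03,CLW11}. A spectral gap is known for loops in hyperbolic space \cite{CLW10}, and for a different measure on $\Omega G$, the heat kernel measure \cite{DL96}. On the other hand, Eberle \cite{Eb02} found compact, simply connected manifolds whose loop spaces have no spectral gap; thus, our results cannot follow from topology alone. We are not aware of an earlier proof of the gap for the pinned Wiener measure on $\Omega G$ or on $\Omega S^n$.

Several of our tools have a history. The flat case is due to Shigekawa \cite{Sh86}, and a Weitzenb\"ock formula on loop groups to Fang and Franchi \cite{FF97}. Kusuoka \cite{Ku92} studied the de Rham cohomology of submanifolds of Wiener space, using locally integrable forms. The comparison of neighbouring fibres by a Girsanov transformation appears in Gross' work. Step (2) uses the method of Combes and Thomas \cite{CT73}, and step (3) that of Serre \cite{Se51}.

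Let us also say what we do not prove. We do not construct the Dirac--Ramond operator on the spinor bundle of \cite{KW20}. That bundle lives over the smooth loops, which have Wiener measure zero. We also do not claim that the gap of $\Box_p$ is uniform in $p$.

The article has three further sections. In Section \ref{sec:analysis} we set up the calculus on spaces of pinned paths and prove the Hardy inequality. In Section \ref{sec:derham} we construct the de Rham complex and determine the domain of $D$. Section \ref{sec:hodge} contains the main results. Appendix \ref{sec:appendix} collects the facts about complexes that we use.

\section{Analysis on spaces of pinned paths}
\label{sec:analysis}

From now on, $G$ is any compact, connected, semisimple Lie group, with an $\Ad$-invariant inner product on its Lie algebra $\g$. Rescaling this inner product changes the variance of Brownian motion, so we lose nothing by working on the time interval $[0,1]$. The letter $C$ denotes constants that depend only on $\g$, its inner product, and the indicated subscripts.

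\subsection{The Wiener measure}

Let $W$ be the space of continuous paths $g:[0,1]\to G$ with $g(0)=e$, and let $\nu$ be the law of Brownian motion. We write $\nu=\int_G\nu_x\,dx$, where $\nu_x$ is the measure of the Brownian bridge from $e$ to $x$, with total mass equal to the heat kernel at $x$. Under $\nu$ and under each $\nu_x$, the path $g$ is a semimartingale on $[0,1]$ \cite{Bi84,Dr94}. Hence the Stratonovich integrals
\begin{equation*}
B(t)=\int_0^t\circ dg\,g^{-1}\quad\text{ and }\quad A(t)=\int_0^tg^{-1}\circ dg
\end{equation*}
are defined. Under $\nu$, each of them is a standard Brownian motion in $\g$ that determines $g$.

If $k$ is a smooth path in $G$ with $k(0)=e$, then
\begin{equation}\label{eq:action}
dB(kg)=k'k^{-1}dt+\Ad(k)\,dB(g)\text{,}\qquad dA(kg)=dA(g)+\Ad(g^{-1})(k^{-1}k')\,dt\text{.}
\end{equation}
We use the quasi-invariance theorem \cite{MM90,Gr91,Dr94} in the form
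\begin{equation}\label{eq:qi}
\int F(kg)\,d\nu_x(g)=\int F\,Z_k\,d\nu_{k(1)x}\text{,}\qquad Z_k=\exp\Big(\int_0^1\la k'k^{-1},dB\ra-\frac12\int_0^1|k'k^{-1}|^2dt\Big)\text{.}
\end{equation}
(For $k$ constant near $1$, this is Girsanov's theorem combined with the Markov property. The general case follows by approximation.)

We measure the size of a path by means of
\begin{equation*}
b=B(1)\text{,}\qquad \beta(t)=B(t)-tb\text{,}\qquad \sigma=\|\beta\|_{L^2[0,1]}\text{,}\qquad \rho=(1+|b|^2+\sigma^2)^{1/2}\text{.}
\end{equation*}
A set of paths is called \emph{bounded} if $\rho$ is bounded on it. The word \emph{locally} and the symbol $L^2_\loc$ refer to bounded sets, unless a finite-dimensional base is indicated. For smooth $f:[0,1]\to\g$ we have
\begin{equation}\label{eq:parts}
\int_0^1\la f,dB\ra=\Big\la\int_0^1f\,dt,b\Big\ra-\int_0^1\la f',\beta\ra\,dt\text{.}
\end{equation}
Consequently $|\log Z_k|\leq C_k\rho$. The same integration by parts in \eqref{eq:action} gives $\rho(kg)\leq C_k\rho(g)$. These constants are uniform for $k$ in $C^2$-bounded sets.

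Let $H$ be the Hilbert space of absolutely continuous paths $h:[0,1]\to\g$ with $h(0)=0$ and $|h|^2=\int_0^1|h'|^2dt<\infty$. It is a Lie algebra under the pointwise bracket.

\begin{definition}\label{def:X}
Let $K\subset G$ be a closed subgroup with Lie algebra $\lk$, and let $L=Ka$ be a coset. The corresponding \emph{space of pinned paths} is
\begin{equation*}
X=\{g\in W\mid g(1)\in L\}\text{,}
\end{equation*}
equipped with the probability measure $\mu$ proportional to $\int_L\nu_x\,dx$, and with the tangent space $\h=\{h\in H\mid h(1)\in\lk\}$.
\end{definition}

For $L=\{e\}$ we obtain $\Omega G$, and for $L=G$ we obtain $W$. The group $\mathcal G$ of smooth paths $k$ with $k(0)=e$ and $k(1)\in K$ acts on $X$. By \eqref{eq:qi}, we have $\int F(kg)\,d\mu=\int FZ_k\,d\mu$. It follows that $F\mapsto F\circ k$ is continuous on $L^2_\loc$. Approximating $F$ by continuous functions, we see that it depends strongly continuously on $k$.

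We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$, and $\la\cdot,\cdot\ra$ and $|\cdot|$ for the pointwise ones.

\subsection{Sobolev functions}

\begin{definition}
Let $E$ be a separable real Hilbert space. A function $F\in L^2_\loc(X,E)$ has \emph{gradient} $\partial F\in L^2_\loc(X,\h\otimes E)$ if, for every smooth $h\in\h$,
\begin{equation*}
F(e^hg)-F(g)=\int_0^1(\partial_hF)(e^{uh}g)\,du
\end{equation*}
almost everywhere. Here $\partial_hF$ is the contraction of $\partial F$ with $h$. The \emph{Sobolev space} $\cS(E)$ consists of the functions with $\|F\|_1^2=\|F\|^2+\|\partial F\|^2<\infty$. We write $\cD(E)\subset\cS(E)$ for the subspace of functions with bounded support.
\end{definition}

The space $\cS(E)$ is complete, and $\cS(\R)$ contains the smooth cylinder functions. If $s\mapsto k_s$ is a smooth curve in $\mathcal G$ and $F\in\cD(E)$, then $s\mapsto F\circ k_s$ is continuously differentiable in $L^2$, with
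\begin{equation}\label{eq:curve}
\frac{d}{ds}F\circ k_s=(\partial_{h_s}F)\circ k_s\text{,}\qquad h_s=\frac{dk_s}{ds}k_s^{-1}\text{.}
\end{equation}
Indeed, $k_{s+r}k_s^{-1}$ is the exponential of a smooth path of the form $rh_s+O(r^2)$. In particular, the product rule holds.

For smooth $h\in H$ we put $a_h=\int_0^1\la h',dB\ra$. This function is locally bounded by \eqref{eq:parts}. Differentiating \eqref{eq:qi} gives
\begin{equation}\label{eq:ibp}
\int\partial_h(FF')\,d\mu=\int a_hFF'\,d\mu
\end{equation}
for $F,F'\in\cD(\R)$ and smooth $h\in\h$. Thus, the formal adjoint of $\partial_h$ is $\partial_h^*=-\partial_h+a_h$. From \eqref{eq:action} we get
\begin{equation}\label{eq:da}
\partial_ha_k=\la h,k\ra+\int_0^1\la[k',h],dB\ra\text{.}
\end{equation}

\begin{lemma}\label{lem:rho}
We have $|\partial b|\leq C\rho$ and $|\partial\rho|\leq C(1+\sigma)$. Moreover, $\cD(E)$ is dense in $\cS(E)$.
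\end{lemma}

\begin{proof}
By \eqref{eq:action} and $dB=b\,dt+d\beta$,
\begin{equation*}
\partial_hB(t)=h(t)+\Big[\int_0^th\,ds,b\Big]+[h(t),\beta(t)]-\int_0^t[h',\beta]\,ds\text{.}
\end{equation*}
Since $\beta(1)=0$, this gives $|\partial_hb|+\|\partial_h\beta\|_{L^2[0,1]}\leq C\rho|h|$. The second summand is orthogonal to $b$, so that $|\la b,\partial_hb\ra|\leq C|b|(1+\sigma)|h|$. Hence $\rho|\partial_h\rho|\leq C\rho(1+\sigma)|h|$.

Now let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The cutoff functions $\chi_n=\chi(n^{-1}\log\rho)$ have bounded support, converge to $1$, and have gradients of size $O(1/n)$. Hence $\chi_nF\to F$ in $\cS(E)$.
\end{proof}

The next lemma expresses the relation $[\partial_h,\partial_k]=-\partial_{[h,k]}$ without second derivatives.

\begin{lemma}\label{lem:comm}
For $F,F'\in\cD(E)$ and smooth $h,k\in\h$ we have
\begin{align}
(\partial_hF,\partial_k^*F')&=(\partial_kF,\partial_h^*F')+(\partial_{[h,k]}F,F')\text{,}\label{eq:comm1}\\
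(\partial_h^*F,\partial_k^*F')&=(\partial_kF,\partial_hF')+\big(\partial_{[k,h]}F+(\partial_ka_h)F,F'\big)\text{.}\label{eq:comm2}
\end{align}
\end{lemma}

\begin{proof}
Put $k_s=\Ad(e^{sh})k$. Then $\partial_k(F\circ e^{sh})=(\partial_{k_s}F)\circ e^{sh}$, and therefore
\begin{equation*}
(F\circ e^{sh},\partial_k^*F')=\big(\partial_{k_s}F,\,Z_{e^{sh}}\cdot F'\circ e^{-sh}\big)\text{.}
\end{equation*}
Differentiation at $s=0$ gives \eqref{eq:comm1}. For \eqref{eq:comm2}, write the left hand side as $-(\partial_hF,\partial_k^*F')+(\partial_k(a_hF),F')$ and insert \eqref{eq:comm1}.
\end{proof}

\subsection{A Hardy inequality}

The following estimate is the key to this article. It is the only place where we need $\g$ to be semisimple. Note that its constants do not depend on the coset $L$.

\begin{theorem}\label{th:hardy}
For all $F\in\cS(E)$ and all $\varepsilon>0$ we have
\begin{equation*}
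\int\sigma^2|F|^2\,d\mu\leq C\|F\|_1^2\quad\text{ and }\quad\int\rho\,|F|^2\,d\mu\leq\varepsilon\|\partial F\|^2+C_\varepsilon\|F\|^2\text{.}
\end{equation*}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:rho} and Fatou's lemma, and after passing to components, we may assume that $F\in\cD(\R)$.

We call a unit vector $h\in H$ \emph{abelian} if $h=\varphi\xi$, where $\xi\in\g$ and $\varphi$ is a smooth real function with $\varphi(0)=\varphi(1)=0$. Such a vector lies in $\h$, and \eqref{eq:da} gives $\partial_ha_h=1$. By \eqref{eq:ibp}, we have $\|a_hF\|^2=\|F\|^2+2(a_hF,\partial_hF)$. Hence
\begin{equation}\label{eq:abelian}
\|a_hF\|^2\leq4\|\partial_hF\|^2+2\|F\|^2\qquad\text{for abelian }h\text{.}
\end{equation}
Let $(\xi_j)$ be an orthonormal basis of $\g$. The paths $h_{n,j}(t)=\sqrt2\,(n\pi)^{-1}\sin(n\pi t)\,\xi_j$ are abelian and orthonormal. By \eqref{eq:parts} and Parseval's identity, $\sigma^2=\sum_{n,j}(n\pi)^{-2}a_{h_{n,j}}^2$. Summing \eqref{eq:abelian} proves the first inequality.

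For the second inequality, fix unit vectors $\xi,\eta\in\g$, and put
\begin{equation*}
y=\la[\xi,\eta],b\ra\text{,}\qquad z=y/\rho\text{.}
\end{equation*}
By Lemma \ref{lem:rho}, we have $|z|+|\partial z|\leq C$. Consider the two orthonormal sequences of abelian vectors
\begin{equation*}
h_n(t)=\sqrt2\,\frac{1-\cos2\pi nt}{2\pi n}\,\xi\text{,}\qquad k_n(t)=\sqrt2\,\frac{\sin2\pi nt}{2\pi n}\,\eta\text{.}
\end{equation*}
We have $\la h_n,k_n\ra=0$ and $\int_0^1[k_n',h_n]\,dt=(2\pi n)^{-1}[\xi,\eta]$. Hence \eqref{eq:da} and \eqref{eq:parts} give
\begin{equation*}
\partial_{h_n}a_{k_n}=\frac{y}{2\pi n}+r_n\text{,}\qquad|r_n|\leq C_n\sigma\text{.}
\end{equation*}
On the other hand, \eqref{eq:ibp} and \eqref{eq:abelian} give
\begin{align*}
\int zF^2\,\partial_{h_n}a_{k_n}\,d\mu&=\int\big(za_{h_n}a_{k_n}F^2-2za_{k_n}F\,\partial_{h_n}F-a_{k_n}F^2\,\partial_{h_n}z\big)\,d\mu\\
&\leq C\big(\|\partial_{h_n}F\|^2+\|\partial_{k_n}F\|^2+\|F\|^2\big)\text{,}
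\end{align*}
with $C$ independent of $n$. We sum over $n\leq N$ and use Bessel's inequality. The terms $r_n$ contribute at most $\int C_N\sigma F^2d\mu\leq\int(\sigma^2+C_N^2)F^2d\mu$, which is controlled by the first inequality. This yields
\begin{equation*}
\log N\int\frac{y^2}{\rho}F^2\,d\mu\leq C\|\partial F\|^2+C_N\|F\|^2\text{,}
\end{equation*}
with $C$ independent of $N$.

Since $\g=[\g,\g]$, the sum of $y^2$ over all pairs $(\xi,\eta)=(\xi_i,\xi_j)$ is at least $C^{-1}|b|^2$. Choosing $N$ large, we obtain the second inequality with $|b|^2/\rho$ in place of $\rho$. Finally, $\rho\leq1+\sigma+|b|^2/\rho$ and $\sigma\leq\varepsilon\sigma^2+\varepsilon^{-1}$.
\end{proof}

\section{The de Rham complex}
\label{sec:derham}

In this section we construct the $L^2$-de Rham complex of a space $X$ of pinned paths. We show that the weak and strong definitions of $d$ agree, and that the form domain of the Laplacian is the Sobolev space.

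\subsection{Differential forms}

A \emph{$p$-form} is a function $X\to\Lambda^p\h$. We abbreviate $\cS^p=\cS(\Lambda^p\h)$ and $\cD^p=\cD(\Lambda^p\h)$. The exterior derivative of $\alpha\in\cS^p$ is
\begin{equation*}
d\alpha(h_0,\dots,h_p)=\sum_i(-1)^i\partial_{h_i}\alpha(\dots,\widehat{h_i},\dots)-\sum_{i<j}(-1)^{i+j}\alpha([h_i,h_j],\dots,\widehat{h_i},\dots,\widehat{h_j},\dots)\text{.}
\end{equation*}
The sign of the second sum reflects that $\mathcal G$ acts from the left.

Let $(e_i)$ be an orthonormal basis of $\h$ consisting of smooth paths. We write $\epsilon_i$ for exterior multiplication by $e_i$, $\iota_i$ for its adjoint, and $\partial_i$ and $a_i$ for $\partial_{e_i}$ and $a_{e_i}$. Since $\sum_i|e_i(t)|^2\leq\dim\g$, we have
\begin{equation}\label{eq:hs}
\sum_i\int_0^1|[e_i,f]|^2\,dt\leq C\int_0^1|f|^2\,dt\qquad\text{for all }f\in L^2([0,1],\g)\text{.}
\end{equation}
We split $d=d_0+\kappa$, where $d_0=\sum_i\epsilon_i\partial_i$ and $\kappa$ is the constant operator given by the second sum. By \eqref{eq:hs}, the bilinear form $(h,k)\mapsto\la l,[h,k]\ra$ has Hilbert--Schmidt norm at most $C|l|$. So $\kappa$ is bounded on $\Lambda^1\h$. Being a derivation, it is bounded on each $\Lambda^p\h$.

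On forms in $\cD^p$ with finitely many non-zero components, the formal adjoint of $d$ is $\delta=\delta_0+\kappa^*$, with $\delta_0=\sum_i\iota_i\partial_i^*$. Such forms are dense in $\cS^p$. We put
\begin{equation*}
q(\alpha)=\|d\alpha\|^2+\|\delta\alpha\|^2\text{.}
\end{equation*}

\begin{proposition}\label{prop:garding}
The operator $\delta$ extends continuously to $\cS^p$, and for all $\alpha\in\cS^p$ we have
\begin{equation*}
C_p^{-1}\|\alpha\|_1^2\leq q(\alpha)+\|\alpha\|^2\leq C_p\|\alpha\|_1^2\text{.}
\end{equation*}
Moreover, $(d\alpha,\gamma)=(\alpha,\delta\gamma)$ for $\gamma\in\cS^{p+1}$, and $(d\alpha,\delta\gamma)=0$ for $\gamma\in\cS^{p+2}$.
\end{proposition}

\begin{proof}
Let $\alpha\in\cD^p$ have finitely many components, and put $\alpha_i=\iota_i\alpha$. The anticommutation relations and \eqref{eq:comm2} give
\begin{align*}
\|d_0\alpha\|^2&=\|\partial\alpha\|^2-\sum_{i,j}(\partial_i\alpha_j,\partial_j\alpha_i)\text{,}\\
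\|\delta_0\alpha\|^2&=\sum_{i,j}(\partial_i\alpha_j,\partial_j\alpha_i)+\sum_{i,j}\big((\partial_{[e_j,e_i]}+\partial_ja_i)\alpha_i,\alpha_j\big)\text{.}
\end{align*}
Define $u_{ij}\in H$ by $u_{ij}'=[e_j,e_i']$. Then $[e_j,e_i]=u_{ij}-u_{ji}$, and \eqref{eq:da} reads $\partial_ja_i=\delta_{ij}-a_{u_{ij}}$. We decompose $u_{ij}(t)=v_{ij}(t)+tm_{ij}$ orthogonally, with $v_{ij}\in\h$ and $m_{ij}\in\lk^\perp$. Since $[e_j,e_i]\in\h$, it equals $v_{ij}-v_{ji}$. Hence
\begin{equation*}
\partial_{[e_j,e_i]}+\partial_ja_i=\delta_{ij}-\partial^*_{v_{ij}}-\partial_{v_{ji}}-\la m_{ij},b\ra\text{.}
\end{equation*}
We obtain the Weitzenb\"ock formula
\begin{equation*}
\|d_0\alpha\|^2+\|\delta_0\alpha\|^2=\|\partial\alpha\|^2+p\|\alpha\|^2-2\sum_{i,j}(\alpha_i,\partial_{v_{ij}}\alpha_j)-\sum_{i,j}\big(\la m_{ij},b\ra\alpha_i,\alpha_j\big)\text{.}
\end{equation*}

By \eqref{eq:hs}, the map $e_i\mapsto\sum_je_j\otimes v_{ij}$ is bounded from $\h$ to $\h\otimes\h$. So the first sum is bounded in absolute value by $Cp\|\alpha\|\|\partial\alpha\|$. The matrix $\la m_{ij},b\ra$ represents the bilinear form $(h,k)\mapsto\int_0^1\la[k,h'],b^\perp\ra\,dt$, where $b^\perp$ is the $\lk^\perp$-component of $b$. Its operator norm is at most $C|b|$. So the second sum is bounded by $Cp\int\rho|\alpha|^2d\mu$. Theorem \ref{th:hardy} with small $\varepsilon$ now gives
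\begin{equation*}
\Big|\,\|d_0\alpha\|^2+\|\delta_0\alpha\|^2-\|\partial\alpha\|^2\Big|\leq\tfrac12\|\partial\alpha\|^2+C_p\|\alpha\|^2\text{.}
\end{equation*}
Since $\kappa$ is bounded, the two inequalities follow.

By continuity, it suffices to check the two identities for forms with finitely many components. The first is then \eqref{eq:ibp}. The second is the usual verification of $d^2=0$ from the Jacobi identity, with \eqref{eq:comm1} supplying the commutators of derivatives.
\end{proof}

\begin{definition}
For forms $\alpha,\omega\in L^2_\loc$, we say that $d\alpha=\omega$ \emph{weakly} if $(\omega,\gamma)=(\alpha,\delta\gamma)$ for all $\gamma\in\cD^{p+1}$. The weak $\delta$ is defined analogously. From now on, $d$ and $\delta$ denote the weak operators, and $\dom d$ is the space of $\alpha\in L^2$ with $d\alpha\in L^2$. Similarly for $\dom\delta$.
\end{definition}

Both operators obey the Leibniz rule for multiplication by locally bounded functions with locally bounded gradient. In particular, the cutoffs $\chi_n$ of Lemma \ref{lem:rho} approximate every form in the graph norms by forms of bounded support.

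\subsection{Paths with free end point}

We first treat the case $X=W$, which is flat. For smooth $f\in H$, let $\ell_f=\int_0^1\la f',dA\ra$. A \emph{polynomial form} is a finite sum of terms $P\,d\ell_{f_1}\wedge\dots\wedge d\ell_{f_p}$, where $P$ is a polynomial in finitely many of the $\ell_f$.

\begin{proposition}\label{prop:flat}
On $W$, the polynomial forms are a core for $d$, we have $d^*=\delta$, and $\dom d\cap\dom\delta=\cS^p$. The polynomial forms are dense in $\cS^p$. The cohomology of $(\dom d,d)$ consists of the constants in degree zero.
\end{proposition}

\begin{proof}
By \eqref{eq:action}, the form $d\ell_f$ is the path in $H$ with derivative $\Ad(g)f'$. Thus $\la d\ell_f,d\ell_{\tilde f}\ra=\la f,\tilde f\ra$. Its derivative in direction $h$ is the path with derivative $[h,\Ad(g)f']$. By \eqref{eq:hs}, its gradient is bounded, and the formula for $d$ shows that $d(d\ell_f)=0$.

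Hence the polynomial forms lie in $\cS^p$, and they constitute the complex of polynomial forms on the Gaussian space of $A$. Let $d_{\mathrm{flat}}$ be the closure of its differential. By Proposition \ref{prop:garding} and duality, $\delta$ agrees with $d_{\mathrm{flat}}^*$ on polynomial forms. So $d$ extends $d_{\mathrm{flat}}$, and it is contained in the adjoint of the restriction of $d^*_{\mathrm{flat}}$ to polynomial forms. By Theorem \ref{th:shigekawa}, that adjoint is $d_{\mathrm{flat}}$. Hence $d=d_{\mathrm{flat}}$, and in the same way $\delta=d_{\mathrm{flat}}^*$. The other claims follow from Theorem \ref{th:shigekawa} and Proposition \ref{prop:garding}.
\end{proof}

\subsection{Moving the end point}

Let $X$ be as in Definition \ref{def:X}, let $\m=\lk^\perp$, and let $U\subset\m$ be a small ball around $0$. For $\xi\in U$ put $k_\xi(t)=e^{t\xi}$. The map
\begin{equation*}
\Phi:U\times X\to W\text{,}\qquad\Phi(\xi,g)=k_\xi g
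\end{equation*}
is a bijection onto the set of paths that end in the open set $e^UL$. Its differential is
\begin{equation*}
R_\xi:\m\oplus\h\to H\text{,}\qquad R_\xi(\eta,h)=(\partial_\eta k_\xi)k_\xi^{-1}+\Ad(k_\xi)h\text{.}
\end{equation*}
This operator depends smoothly on $\xi$ in the operator norm, and $R_0$ is an isometric isomorphism. We take $U$ so small that all $R_\xi$ are invertible, and define $\Phi^*\omega=\Lambda^pR_\xi^*\,(\omega\circ\Phi)$.

On $U\times X$ we use the product metric and the measure $d\xi\,d\mu$. A form is \emph{Sobolev} if it is square-integrable together with its first derivatives in $\xi$ and its gradient along $X$. The exterior derivative is the sum of those of the two factors. A form is a \emph{test form} if it is Sobolev and supported in the product of a compact subset of $U$ and a bounded subset of $X$. Weak derivatives are defined by means of test forms.

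\begin{lemma}\label{lem:tube}
\begin{enumerate}[(a)]
\item There is a constant $c\geq1$ with $c^{-1}\rho\leq\rho\circ\Phi\leq c\rho$. Moreover, $\Phi^*\nu=w\,d\xi\,d\mu$ with $w=j(\xi)e^{-\la\xi,b\ra}$, for a smooth positive function $j$.
\item $\Phi^*$ identifies the test forms on $U\times X$ with the forms in $\cD^p$ on $W$ that are supported over compact subsets of $U$. It commutes with $d$ on these forms.
\item $\Phi^*$ commutes with the weak exterior derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound on $\rho$ was noted after \eqref{eq:parts}. By \eqref{eq:action}, we have $\la\xi,b(k_\xi g)\ra=|\xi|^2+\la\xi,b(g)\ra$, and hence $Z_{k_\xi}(k_\xi g)=e^{\la\xi,b(g)\ra+|\xi|^2/2}$. In the coordinates $(\xi,x)\in U\times L$, the Haar measure has a smooth positive density that depends only on $\xi$. The formula now follows from \eqref{eq:qi}.

(b) Since $R_\xi$ is smooth in $\xi$, the first claim reduces to the chain rule $\partial(F\circ\Phi)=R_\xi^*(\partial F)\circ\Phi$ for functions, in both directions. For a polynomial $F$ multiplied by smooth cutoffs in $\rho$ and $\xi$, the chain rule holds pointwise by \eqref{eq:action}. These functions are dense by Proposition \ref{prop:flat}.

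Conversely, the finite sums of functions $\theta(\xi)F(g)$, with $\theta\in C_c^\infty(U)$ and $F\in\cD(\R)$, are dense among the test functions on $U\times X$. For smooth $h\in H$ and small $s$ we can write $e^{sh}k_\xi=k_{\xi(s)}l_s$, where $l_s$ is a smooth curve in $\mathcal G$ that depends only on $h$ and $\xi$. Thus $e^{sh}\Phi(\xi,g)=\Phi(\xi(s),l_sg)$, and the chain rule follows from \eqref{eq:curve}, applied for each fixed $\xi$.

By the chain rule and the Leibniz rule, the identity $d\Phi^*=\Phi^*d$ reduces to the case of constant $1$-forms. There it follows from the Maurer--Cartan equation for $\xi\mapsto k_\xi$ and the fact that $\Ad(k_\xi)$ preserves brackets.

(c) The map $\gamma\mapsto\gamma'=w\,\Lambda^pR_\xi^{-1}(\gamma\circ\Phi)$ is a bijection of test forms by (b), because $w^{\pm1}$ and their gradients are bounded on the supports in question. It satisfies $(\omega,\gamma)=(\Phi^*\omega,\gamma')$. By (b) and duality it commutes with $\delta$, which proves the claim.
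\end{proof}

\subsection{The domain of the Dirac operator}

\begin{theorem}\label{th:domain}
On every space $X$ of pinned paths, the following holds.
\begin{enumerate}[(a)]
\item $\cD^p$ is a core for $d$. In particular, $d^2=0$ and $d^*=\delta$.
\item $\dom d\cap\dom d^*=\cS^p$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts it suffices to consider forms $\alpha$ of bounded support. For (b), this uses Proposition \ref{prop:garding}. Choose $\theta\in C_c^\infty(U)$ with $\int\theta\,d\xi=1$. Let $\tilde\alpha$ be the form on $W$ with $\Phi^*\tilde\alpha=\theta\alpha$, extended by zero. If $\alpha\in\dom d$, then $\tilde\alpha\in\dom d$ by Lemma \ref{lem:tube}.

(a) By Proposition \ref{prop:flat}, $\tilde\alpha$ is the limit of Sobolev forms $\omega_n$ in the graph norm of $d$. After multiplication by a fixed cutoff, we may assume that all $\Phi^*\omega_n$ are test forms with a common support. We restrict $\Phi^*\omega_n$ to the slices $\{\xi\}\times X$ and integrate over $\xi$. This gives forms $\alpha_n\in\cD^p$ with $\alpha_n\to\alpha$ and $d\alpha_n\to d\alpha$. The remaining statements follow from Proposition \ref{prop:garding}.

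(b) We have to show that $\alpha\in\dom d\cap\dom\delta$ implies $\alpha\in\cS^p$. For every $(p-1)$-form $\omega\in\cD^{p-1}$ on $W$, Fubini's theorem gives
\begin{equation*}
(\theta\alpha,\Phi^*d\omega)=(\theta\,\delta\alpha,\Phi^*\omega)\text{.}
\end{equation*}
The left hand side is the inner product on $W$ of $w^{-1}\Lambda^p(R_\xi R_\xi^*)\tilde\alpha$ with $d\omega$. Hence this form lies in $\dom\delta$. By the Leibniz rule, so does $\Lambda^p(R_\xi R_\xi^*)\tilde\alpha$.

We write the latter form as $(1+N)\tilde\alpha$, where $N$ is the product of $\Lambda^p(R_\xi R_\xi^*)-1$ with a cutoff in $\xi$ that equals $1$ on the support of $\theta$. Thus, $N$ is a smooth operator-valued function of the end point of a path. By shrinking $U$, we can make $n_0=\sup|N|$ as small as we like.

Let $\Pi$ be the orthogonal projection onto the closed $p$-forms on $W$. Then
\begin{equation*}
(1-\Pi)\tilde\alpha\in\dom d\cap\ker d^*\quad\text{ and }\quad\Pi(1+N)\tilde\alpha\in\ker d\cap\dom d^*\text{.}
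\end{equation*}
Both forms are Sobolev by Proposition \ref{prop:flat}. So their sum $(1+\Pi N)\tilde\alpha$ is Sobolev.

We equip the Sobolev forms on $W$ with the norm $(q(\omega)+\lambda^2\|\omega\|^2)^{1/2}$, for which $\Pi$ is a contraction. We have $\|\partial(N\omega)\|\leq n_0\|\partial\omega\|+\sup|\partial N|\,\|\omega\|$. By Proposition \ref{prop:garding}, the norm of $N$ is therefore at most $\frac12$ if we first choose $n_0$ small and then $\lambda$ large. Hence $1+\Pi N$ is invertible, both on $L^2$ and on the Sobolev space. It follows that $\tilde\alpha$ is Sobolev, and Lemma \ref{lem:tube}(b) gives $\alpha\in\cS^p$.
\end{proof}

Thus $(\dom d,d)$ is a Hilbert complex in the sense of Appendix \ref{sec:hilbert}. We denote its cohomology by $H^p_{(2)}(X)$. The operator $D=d+d^*$ is self-adjoint, and $\Box_p$ is the operator associated with the closed form $q$ on $\cS^p$.

\section{The Hodge theorem}
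\label{sec:hodge}

This section contains our main results. We first show that exponential weights do not affect the cohomology, and then compute the cohomology from the path fibration.

\subsection{Exponential weights}

For a function $\psi$ on $X$ with $|\psi|\leq \mathrm{const}\cdot\rho$, let $\cC(\psi)$ be the complex of forms $\alpha$ with $e^\psi\alpha\in L^2$ and $e^\psi d\alpha\in L^2$. For $s\geq0$ we put $\cC_s=\cC(s\rho)$, and we put $\cC_+=\bigcup_{s>0}\cC_s$. Thus, $\cC_0=\dom d$.

\begin{proposition}\label{prop:weights}
For each $p$ there is a number $s_p>0$, independent of the coset $L$, such that the inclusion $\cC_s\subset\cC_0$ induces an isomorphism on $H^p$ for all $0\leq s\leq s_p$. In particular, $H^p(\cC_+)=H^p_{(2)}(X)$. Moreover, every harmonic $p$-form lies in $\cC_{s_p}$.
\end{proposition}

\begin{proof}
We work in degrees at most $p+1$. By Theorem \ref{th:hardy} and Proposition \ref{prop:garding},
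\begin{equation}\label{eq:formbound}
\int(\rho+|\partial\rho|^2)|\alpha|^2\,d\mu\leq C_p\big(q(\alpha)+\|\alpha\|^2\big)
\end{equation}
for all Sobolev forms $\alpha$; here we have also used Lemma \ref{lem:rho}. Let $\chi$ be a smooth function of $\rho$ with bounded support and values in $[0,2]$, which equals $2$ where $\rho\leq2C_p$. Then \eqref{eq:formbound} implies
\begin{equation*}
q_\chi(\alpha):=q(\alpha)+(\chi\alpha,\alpha)\geq\|\alpha\|^2\text{.}
\end{equation*}
By Theorem \ref{th:domain}, the operator $\Box+\chi$ has a bounded inverse $Q$ with values in the Sobolev forms.

\emph{Step 1.} We claim that for small $s\geq0$,
\begin{equation}\label{eq:ct}
e^{s\rho}f\in L^2\quad\Longrightarrow\quad e^{s\rho}Qf\in L^2\ \text{ and }\ e^{s\rho}d^*Qf\in L^2\text{.}
\end{equation}
Let $\phi=\tau(\rho)$, where $\tau$ is smooth, equals the identity on $[0,n]$, is constant on $[2n,\infty)$, and satisfies $0\leq\tau'\leq1$. Then $\phi$ and $\partial\phi$ are bounded. Put $u=Qf$ and $v=e^{s\phi}u$. We pair the equation $(\Box+\chi)u=f$ with $e^{2s\phi}u$. The Leibniz rule gives
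\begin{equation*}
q_\chi(v)-s^2\int|\partial\phi|^2|v|^2\,d\mu=(e^{s\phi}f,v)\text{.}
\end{equation*}
By \eqref{eq:formbound}, the integral is at most $2C_p\,q_\chi(v)$. Put $s_p=(4C_p)^{-1/2}$. For $s\leq s_p$ we obtain $q_\chi(v)^{1/2}\leq2\|e^{s\rho}f\|$. This bounds $\|e^{s\phi}u\|$ and $\|e^{s\phi}d^*u\|$ independently of $n$. Letting $n\to\infty$ proves \eqref{eq:ct}. A harmonic form satisfies $\alpha=Q(\chi\alpha)$, so the last claim of the proposition follows.

\emph{Step 2.} Let $\gamma\in\dom d$ have degree at most $p$, and suppose that $e^{s\rho}d\gamma\in L^2$. We claim that $\gamma$ differs from an element of $\cC_s$ by an element of $d(\dom d)$. Put $u=Q\gamma$ and $\omega=du$. Then
\begin{equation*}
\gamma-dd^*u=d^*\omega+\chi u\text{.}
\end{equation*}
This equation shows that $d^*\omega\in\dom d$. Since $d\omega=0$, the form $\omega$ lies in the domain of $\Box$. Applying $d$ to the equation, we find
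\begin{equation*}
(\Box+\chi)\omega=d\gamma-d\chi\wedge u\text{.}
\end{equation*}
The form $d\chi$ is bounded and has bounded support. So \eqref{eq:ct} gives $e^{s\rho}d^*\omega\in L^2$, and therefore $\gamma-dd^*u\in\cC_s$.

Applied to closed $p$-forms, Step 2 shows that $H^p(\cC_s)\to H^p(\cC_0)$ is surjective. Applied to primitives of forms in $\cC_s$, it shows that this map is injective.
\end{proof}

\subsection{The path fibration}

Let $K\subset G$ be a closed subgroup, let $M=G/K$, and consider
\begin{equation*}
\pi:W\to M\text{,}\qquad\pi(g)=g(1)K\text{.}
\end{equation*}
The fibre $X_x$ over $x=aK$ is the space of pinned paths for the coset $aK=(aKa^{-1})a$. The corresponding map $\Phi$ of Lemma \ref{lem:tube} is a trivialization of $\pi$ over a neighbourhood of $x$.

For an open set $V\subset M$, let $\cF^p(V)$ be the space of $p$-forms $\alpha$ on $\pi^{-1}(V)$ with the following property. Each point of $V$ has a neighbourhood $V'$ for which there is an $s>0$ such that $e^{s\rho}\alpha$ and $e^{s\rho}d\alpha$ are square-integrable on $\pi^{-1}(V')$. This defines a complex $\cF$ of sheaves on $M$. It is a differential graded module over the sheaf of smooth forms on $M$, which act by pullback and exterior multiplication. Since $M$ is compact, $\cF(M)$ is the complex $\cC_+$ of $W$.

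\begin{proposition}\label{prop:local}
The cohomology sheaves of $\cF$ are locally constant, and their stalks at $x\in M$ are the spaces $H^p_{(2)}(X_x)$.
\end{proposition}

\begin{proof}
Put $X=X_x$, and use $\Phi$ to identify a neighbourhood of $x$ with $U$. Fix $\xi_0\in U$, and let $X'$ be the fibre over $\xi_0$. Left multiplication by $k_{\xi_0}$ maps $X$ onto $X'$. By \eqref{eq:qi}, it identifies the complex $\cC_s$ of $X'$ with the complex
\begin{equation*}
\cC'_s=\cC\big(s\,\rho\circ k_{\xi_0}-\tfrac12\la\xi_0,b\ra\big)
\end{equation*}
on $X$. We put $\cC'_+=\bigcup_{s>0}\cC'_s$.

We first compute the stalk of $\cF$ at $\xi_0$. On the ball of radius $r$ around $\xi_0$ we have $|\la\xi-\xi_0,b\ra|\leq r\rho$. For $r$ small compared to $s$, this is absorbed by decreasing $s$. So Lemma \ref{lem:tube} identifies the stalk with the complex of germs of forms $\alpha$ on $U\times X$ for which
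\begin{equation*}
e^{s\rho-\la\xi_0,b\ra/2}\,\alpha\quad\text{ and }\quad e^{s\rho-\la\xi_0,b\ra/2}\,d\alpha
\end{equation*}
are square-integrable near $\{\xi_0\}\times X$, for some $s>0$.

These weights do not depend on $\xi$. We may therefore apply the Poincar\'e lemma in the variable $\xi$. Cartan's homotopy operator, averaged over the choice of the centre, is a bounded operator $T$ on the $L^2$-forms on a ball \cite{IL93}. Hence it is also bounded on $L^2$-forms with values in a Hilbert space. We have
\begin{equation*}
dT+Td=1-\mathrm{pr}^*\circ\mathrm{av}\text{,}
\end{equation*}
where $\mathrm{pr}$ is the projection to $X$, and $\mathrm{av}$ is the corresponding average of the restrictions to the slices. This identity is classical for forms that are smooth in $\xi$, and extends to all germs by mollification in $\xi$. Since $\mathrm{av}\circ\mathrm{pr}^*=1$, the map $\mathrm{pr}^*$ is a quasi-isomorphism from $\cC'_+$ to the stalk. By Proposition \ref{prop:weights}, the stalk has cohomology $H^p_{(2)}(X')$.

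Now fix $p$. With $c$ as in Lemma \ref{lem:tube}(a), put $t_1=s_p$, $t_2=t_1/2c$ and $t_3=t_2/2c$. If $|\xi_0|<t_3$, then comparison of the weights gives inclusions
\begin{equation*}
\cC_{t_1}\subset\cC'_{t_2}\subset\cC_{t_3}\subset\cC'_0\text{.}
\end{equation*}
We apply Proposition \ref{prop:weights} to both $X$ and $X'$. It shows that the two composites $\cC_{t_1}\subset\cC_{t_3}$ and $\cC'_{t_2}\subset\cC'_0$ are isomorphisms on $H^p$. Hence all three inclusions are isomorphisms on $H^p$. The same holds for $\cC'_{t_2}\subset\cC'_+$.

Thus, over the part of $U$ where $|\xi|<t_3$, the map $\mathrm{pr}^*$ sends $H^p(\cC_{t_1})$ to sections of the $p$-th cohomology sheaf, and it induces an isomorphism onto every stalk. So this sheaf is constant there.
\end{proof}

\subsection{Harmonic forms and the spectral gap}

If $X$ is the space of paths from $e$ to $K$, then the projection $X\to\Omega(G/K)$ is a fibration with contractible fibres. So $X$ is a model for the loop space of $G/K$. We can now prove our main result.

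\begin{theorem}\label{th:main}
Let $G$ be a compact, connected, semisimple Lie group, and let $K\subset G$ be a closed subgroup such that $M=G/K$ is simply connected. Let $X$ be the space of continuous paths from $e$ to $K$, equipped with the conditioned Wiener measure. Then the following holds for every $p\geq0$.
\begin{enumerate}[(a)]
\item The exterior derivative has closed range, and $H^p_{(2)}(X)\cong H^p(\Omega M,\R)$.
\item The operator $\Box_p$ is Fredholm. More precisely, $\ker\Box_p\cong H^p(\Omega M,\R)$, and there is a $\lambda_p>0$ such that the spectrum of $\Box_p$ is contained in $\{0\}\cup[\lambda_p,\infty)$.
\item Every harmonic $p$-form $\alpha$ satisfies $e^{s_p\rho}\alpha\in L^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Propositions \ref{prop:flat} and \ref{prop:weights} to $W$. They show that the cohomology of $\cF(M)$ is $\R$, concentrated in degree zero. By Proposition \ref{prop:local}, the cohomology sheaves of $\cF$ are locally constant, with stalks $H^p_{(2)}(X)$ at the base point. Lemma \ref{lem:serre} now gives $H^p_{(2)}(X)\cong H^p(\Omega M,\R)$, and these spaces are finite-dimensional. Lemma \ref{lem:hilbert} yields (a) and (b). Part (c) is contained in Proposition \ref{prop:weights}.
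\end{proof}

If $G$ is simply connected, we may take $K=\{e\}$. Then $H^*(\Omega G,\R)$ is a polynomial algebra on generators of degrees $2m_1,\dots,2m_r$, which gives the index formula stated in the introduction. In degree zero we obtain the following.

\begin{corollary}\label{co:gap}
In the situation of Theorem \ref{th:main}, every $F\in\cS(\R)$ satisfies
\begin{equation*}
\Var_\mu(F)\leq\lambda_0^{-1}\int_X|\partial F|^2\,d\mu\text{.}
\end{equation*}
In particular, the Poincar\'e inequality holds for the pinned Wiener measure on the based loop group of every compact, simply connected Lie group.
\end{corollary}

\begin{remark}
For simply connected $G$, the Hodge theorem carries over to the free loop group $LG$. We equip its tangent space with the norm $(|h(0)|^2+\int_0^1|h'|^2dt)^{1/2}$. Then the map $G\times\Omega G\to LG$, $(x,g)\mapsto xg$, is an isometry, and we give $LG$ the product of the Haar measure and $\mu$. The $L^2$-de Rham complex of $LG$ is the tensor product of those of $G$ and $\Omega G$. By the K\"unneth theorem for Hilbert complexes \cite{BL92}, its Laplacians are Fredholm, with kernels $H^p(LG,\R)$.
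\end{remark}

\subsection{Loop spaces of symmetric spaces}

Let $M$ be a compact Riemannian manifold with base point $o$. We equip $\Omega M$ with the law of the Brownian bridge $\gamma$ from $o$ to $o$. For a cylinder function $F=f(\gamma(t_1),\dots,\gamma(t_n))$, let $v_i\in T_oM$ be the gradient of $f$ in the $i$-th variable, transported back along $\gamma$ by Levi-Civita parallel transport. The usual $H^1$-gradient $\nabla F$ on loop space has the norm
\begin{equation*}
|\nabla F|^2=\sum_{i,j}\Gamma(t_i,t_j)\la v_i,v_j\ra\text{,}\qquad\Gamma(s,t)=\min(s,t)-st\text{.}
\end{equation*}

\begin{theorem}\label{th:symmetric}
Let $M$ be a compact, simply connected Riemannian symmetric space. Then there is a constant $C_M$ such that $\Var(F)\leq C_M\,\mathbb E|\nabla F|^2$ for all smooth cylinder functions $F$ on $\Omega M$.
\end{theorem}

\begin{proof}
We lift $F$ to a group and integrate out the redundant noise, as in \cite{ELL99}. Write $M=K\backslash G$, where $G$ is the identity component of the isometry group. Then $G$ is semisimple, and the metric of $M$ is induced by an $\Ad$-invariant inner product on $\g=\lk\oplus\lp$. We identify $T_oM$ with $\lp$.

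Split $B=B_\lk+B_\lp$. Let $k$ solve $dk=\circ dB_\lk\,k$ with $k(0)=e$, and write $g=k\hat g$. Then $\hat g$ solves $d\hat g=\circ d\hat B\,\hat g$, where $\hat B=\int\Ad(k^{-1})\,dB_\lp$ is a Brownian motion in $\lp$ that is independent of $k$. The path $\gamma=Kg=K\hat g$ is a Brownian motion in $M$. Its horizontal lift is $\hat g$, which implements parallel transport. The condition $g(1)\in K$ involves only $\hat g$. Under $\mu$, the path $\gamma$ is therefore a Brownian bridge, and $k$ is an independent Brownian motion in $K$.

We regard $F$ as a function on the space $X$ of paths from $e$ to $K$. Then
\begin{equation*}
\partial_hF=\sum_i\la\Ad(k(t_i))v_i,h_\lp(t_i)\ra\text{,}
\end{equation*}
where $h_\lp$ ranges over the finite energy paths in $\lp$ that vanish at both ends. Let $\mathsf C\geq0$ be the operator $-\frac12\sum_j\operatorname{ad}(\eta_j)^2$ on $\lp$, for an orthonormal basis $(\eta_j)$ of $\lk$. It commutes with $\Ad(K)$. Taking the expectation over $k$, we get
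\begin{equation*}
\mathbb E_k|\partial F|^2=\sum_{i,j}\Gamma(t_i,t_j)\la v_i,e^{-|t_i-t_j|\mathsf C}v_j\ra\text{.}
\end{equation*}
By Corollary \ref{co:gap}, it suffices to bound this by a multiple of $|\nabla F|^2$.

We diagonalize $\mathsf C$, and so replace it by a number $\lambda\geq0$. With $\psi(t)=(1-t)e^{-\lambda t}$ we have
\begin{equation*}
\Gamma(s,t)e^{-\lambda|s-t|}=\psi(s)\psi(t)\int_0^{\min(s,t)}\frac{e^{2\lambda r}(1+2\lambda r(1-r))}{(1-r)^2}\,dr\text{.}
\end{equation*}
The numerator is bounded by a constant $C_\lambda$. Using the same identity for $\lambda=0$, we obtain
\begin{align*}
\sum_{i,j}\Gamma(t_i,t_j)e^{-\lambda|t_i-t_j|}\la v_i,v_j\ra&\leq C_\lambda\int_0^1\Big|\sum_{t_i>r}\psi(t_i)v_i\Big|^2\frac{dr}{(1-r)^2}\\
&=C_\lambda\sum_{i,j}\Gamma(t_i,t_j)\la e^{-\lambda t_i}v_i,e^{-\lambda t_j}v_j\ra\text{.}
\end{align*}
The last sum is the squared norm of the functional $h\mapsto\sum_i\la v_i,e^{-\lambda t_i}h(t_i)\ra$ on $H^1_0([0,1],\lp)$. Multiplication by $e^{-\lambda t}$ is bounded on this space. So the sum is at most a constant times $|\nabla F|^2$.
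\end{proof}

\appendix

\section{Complexes}
\label{sec:appendix}

\subsection{Hilbert complexes}
\label{sec:hilbert}

A \emph{Hilbert complex} is a sequence of Hilbert spaces, connected by closed, densely defined operators $d$ that map $\dom d$ into $\ker d$. Its cohomology is $\ker d/\operatorname{im}d$, without closure. Its Laplacians $\Box_p=dd^*+d^*d$ are self-adjoint, with form domain $\dom d\cap\dom d^*$. We use the following standard fact \cite[Section 2]{BL92}.

\begin{lemma}\label{lem:hilbert}
If all cohomology groups of a Hilbert complex are finite-dimensional, then $d$ has closed range in every degree, each $\Box_p$ is Fredholm, and $\ker\Box_p$ is isomorphic to the $p$-th cohomology group.
\end{lemma}

The Gaussian case is due to Shigekawa \cite{Sh86}. It follows from the decomposition into Wiener chaos, on which $\Box_p$ acts as the number operator plus $p$.

\begin{theorem}\label{th:shigekawa}
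On an abstract Wiener space, let $d_{\mathrm{flat}}$ be the closure of the exterior derivative on polynomial forms. Then the polynomial forms are a core for $d_{\mathrm{flat}}^*$, and they are dense in $\dom d_{\mathrm{flat}}\cap\dom d^*_{\mathrm{flat}}$ for the joint graph norm. The cohomology of $d_{\mathrm{flat}}$ consists of the constants in degree zero.
\end{theorem}

\subsection{A comparison lemma}

The following lemma is a sheaf-theoretic form of the classical computation of the cohomology of a loop space. We denote by $\mathcal A$ the sheaf of smooth differential forms.

\begin{lemma}\label{lem:serre}
Let $M$ be a closed, simply connected manifold. Let $\cF$ be a sheaf of differential graded $\mathcal A$-modules on $M$, concentrated in non-negative degrees. Suppose that its cohomology sheaves are locally constant, and that the cohomology of $\cF(M)$ is $\R$, concentrated in degree zero. Then the stalks of the $p$-th cohomology sheaf are isomorphic to $H^p(\Omega M,\R)$, and they are finite-dimensional.
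\end{lemma}

\begin{proof}
We use the Sullivan model of the path fibration \cite[Section 16]{FHT01}. Put $Z=H^*(\Omega M,\R)$, which is finite-dimensional in each degree. There is a differential on the $\mathcal A(M)$-module $\mathcal A(M)\otimes Z$ whose cohomology is spanned by $1\otimes1$, and such that
\begin{equation*}
d(1\otimes z)\in\mathcal A^{\geq2}(M)\otimes Z^{<\deg z}\text{.}
\end{equation*}
Let $\mathcal P=\mathcal A\otimes Z$ be the corresponding complex of sheaves. Over a ball, we filter it by the degree in $Z$. By the Poincar\'e lemma, the associated graded complex has cohomology $Z$. There are no higher differentials, because they would raise the total degree while lowering the degree in $Z$. So the cohomology sheaves of $\mathcal P$ are locally constant, with stalks $Z^p$.

We construct an $\mathcal A$-linear chain map $f:\mathcal P\to\cF$ by induction on the degree of a basis of $Z$. We send $1$ to a generator of $H^0(\cF(M))$. If $z$ has positive degree, then $f(dz)$ is already defined. It is closed and of positive degree, and we let $f(z)$ be a primitive of it. By construction, $f$ is a quasi-isomorphism on global sections.

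The cone of $f$ is a complex of fine sheaves that is bounded below. It has locally constant cohomology sheaves, and its hypercohomology vanishes. Suppose that it has a non-zero cohomology sheaf, and let $\mathcal H$ be the one of lowest degree. Then $H^0(M,\mathcal H)$ is the hypercohomology in that degree. But $H^0(M,\mathcal H)\neq0$, since $M$ is simply connected. This contradiction shows that $f$ is a quasi-isomorphism on stalks.
\end{proof}

\end{document}
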